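\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}

\title[Scarring on a hypersurface]{Ergodic manifolds with eigenfunctions scarring on a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
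In every dimension $n\ge3$ we construct smooth closed Riemannian manifolds which have ergodic geodesic flow but are not quantum uniquely ergodic. They contain a totally geodesic hyperbolic hypersurface $M$, and they have a sequence of exact eigenfunctions whose microlocal lifts converge to the Liouville measure of $S^*M$.

Given any $\omega(j)\to0$, the sequence can be made to contain at least $\omega(j)j$ of the first $j$ eigenfunctions for infinitely many $j$. In these dimensions ergodicity therefore implies no rate in the quantum ergodicity theorem.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the eigenfunctions which the quantum ergodicity theorem leaves out. Let $(N,g)$ be a smooth closed Riemannian manifold of dimension $n$, and let $\{\phi_j\}_{j\ge1}$ be an orthonormal basis of eigenfunctions of $-\Delta_g$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. We regard functions $\alpha\in C^\infty(S^*N)$ as symbols of degree zero and fix a quantization $\Op$. The \emph{microlocal lift} of $\phi_j$ is the distribution
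\[
\mu_j(\alpha)=\langle\Op(\alpha)\phi_j,\phi_j\rangle .
\]
Limits of subsequences of the $\mu_j$ are probability measures invariant under the geodesic flow, called \emph{quantum limits}. We write $L_N$ for the Liouville probability measure on $S^*N$. If $M\subset N$ is totally geodesic, then $L_M$ is also an invariant measure on $S^*N$.

\begin{defn}
An infinite set $\cJ$ of indices is \emph{exceptional with limit} $\mu$ if $\mu_j\to\mu$ along $\cJ$ and $\mu\ne L_N$.
\end{defn}

We prove the following.

\begin{theorem*}[see Theorem \ref{t:main}]
Let $n\ge3$ and let $\omega(j)$ be positive numbers tending to zero. There is a smooth closed Riemannian $n$-manifold with ergodic geodesic flow, containing a totally geodesic hypersurface $M$, for which every orthonormal eigenbasis has an exceptional set $\cJ$ with limit $L_M$ such that
\begin{equation}\label{e:count}
\#\big(\cJ\cap[1,j]\big)\ge\omega(j)\,j\qquad\text{for infinitely many }j.
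\end{equation}
\end{theorem*}

We first describe the two problems which this answers and the construction from which we start. The full statement is in Section \ref{s:results}.

\subsection{Exceptional sequences}

The theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Sh,Z87,CdV} says that if the geodesic flow is ergodic for $L_N$, then $\mu_j\to L_N$ along a set of density one. Equivalently, the \emph{quantum variance}
\[
S_j(\alpha)=\frac1j\sum_{i\le j}\big|\mu_i(\alpha)-L_N(\alpha)\big|^2
\]
tends to zero for every $\alpha$. The manifold is \emph{quantum uniquely ergodic} (QUE) if there are no exceptional sets. Rudnick and Sarnak \cite{RS} conjectured that negatively curved manifolds are QUE.

Ergodicity does not suffice in dimension two. Hassell \cite{Ha} proved that almost every stadium billiard has an exceptional set, and the appendix to that paper, written with Hillairet, treats closed surfaces containing a flat cylinder. Quasimodes for such surfaces had been studied by Donnelly \cite{Do}. Recently Li and Zworski \cite{LZ} found ergodic planar billiards with eigenfunctions whose whole mass concentrates in the rectangular part.

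These arguments compare a quasimode with the eigenfunctions in a spectral window of length $O(1)$ or $o(1)$. They rely on the mean spacing of the eigenvalues being of order one. In dimension $n$ the mean spacing near $E$ is of order $E^{1-n/2}$, and to our knowledge the following has remained open.

\begin{problem}\label{p:one}
Is there a smooth closed manifold of dimension at least three which has ergodic geodesic flow and is not QUE?
\end{problem}

A second question is how large an exceptional set can be. In negative curvature Zelditch \cite{Z94} showed that $S_j(\alpha)=O(1/\log j)$. For general ergodic flows the quantum ergodicity theorem gives only $\#(\cJ\cap[1,j])=o(j)$.

\begin{problem}\label{p:two}
Is the bound $o(j)$ the best possible for Laplacians with ergodic geodesic flow?
\end{problem}

Using an adiabatic approximation, B\"acker, Schubert and Stifter \cite{BSS} predicted that suitable chaotic billiards have about $j^\delta$ exceptional modes, with $\delta<1$ arbitrarily close to one. The coupling of these modes to the rest of the spectrum was later examined in \cite{LBK}. Both studies are heuristic and numerical. In the model setting of quantized torus maps, arbitrarily slow convergence was proved by Marklof and Rudnick \cite{MR}.

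\subsection{Quasimodes on totally geodesic submanifolds}

Our starting point is the transfer principle of Eswarathasan and Silberman \cite{ES}, which builds on \cite{CP,Br,EN}. Near a totally geodesic submanifold $M$ of a hyperbolic manifold the metric is a warped product. They multiply an eigenfunction of $M$ by a function concentrated in the transverse variable, and so obtain quasimodes of the ambient manifold with limit $L_M$. Their transverse operator is an inverted oscillator, and at energy $E$ their quasimodes have width of order $\sqrt E/\log E$. This is much too large to say anything about individual eigenfunctions.

We use the same ansatz with the warping reversed, so that the transverse potential has a well. The quasimodes then have exponentially small width, and their number is a positive fraction of the Weyl count. The difficulty is now classical, since the well traps an open set of geodesics. When $M$ is a closed geodesic on a surface, the KAM theorem typically makes the trapping stable. We show that when $\dim M\ge2$, the hyperbolicity along $M$ allows an arbitrarily small perturbation to make the whole flow ergodic.

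\subsection{Results of this paper}\label{s:results}

Let $M$ be a closed connected orientable hyperbolic manifold of dimension $m\ge2$ which contains an immersed closed totally geodesic surface. For $m=2$ the last condition is empty. Examples for every $m$ come from the form $x_1^2+\dots+x_m^2-\sqrt2x_0^2$ over $\mathbb Z[\sqrt2]$. Put $N=M\times S^1$ and $n=m+1$.

In Definition \ref{d:G} we introduce a Baire space $\cG$ of smooth metrics on $N$, with the $C^\infty$ topology. For each of them $M\times\{0\}$ is totally geodesic and homothetic to $M$, and we identify it with $M$.

\begin{theo}\label{t:main}
Let $\omega(j)>0$ tend to zero.
\begin{enumerate}
\item The geodesic flow is ergodic for a residual set of $g\in\cG$.
\item Every $g\in\cG$ has a quantum limit which is singular with respect to $L_N$.
\item For a residual set of $g\in\cG$, every orthonormal eigenbasis has an exceptional set $\cJ$ with limit $L_M$ which satisfies \eqref{e:count}.
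\end{enumerate}
\end{theo}

This answers Problems \ref{p:one} and \ref{p:two} affirmatively in every dimension $n\ge3$. The failure of equidistribution in (3) is visible in physical space.

\begin{cor}
For every $n\ge3$ and every $\omega(j)\to0$ there are a smooth closed $n$-manifold $N$ with ergodic geodesic flow and a function $\alpha\in C^\infty(N)$ such that, for every eigenbasis, $S_j(\alpha)\ge\omega(j)$ for infinitely many $j$.
\end{cor}

\begin{proof}
Take a metric satisfying (1) and (3), and a function $\alpha$ of mean zero which equals $2$ on $M$. Then $\mu_i(\alpha)\to2$ along $\cJ$, and the claim follows from \eqref{e:count}.
\end{proof}

\subsection{Outline of the proof and further remarks}

Away from the covectors normal to the slices $M\times\{t\}$, the geodesic flow is partially hyperbolic. Its rates are proportional to the tangential momentum $I$, so they are not bounded below. In Section \ref{s:ph} we recover uniformity by measuring time with $\int I\,ds$ and distance with a metric invariant under dilations.

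In Section \ref{s:density} we show that the density points of an invariant set form a union of stable and unstable leaves. This strategy is due to Grayson, Pugh and Shub \cite{GPS}, and was carried out in great generality by Burns and Wilkinson \cite{BW}. Their theorems require uniform partial hyperbolicity on a compact manifold, so we give a direct proof. It is short because our center is nearly isometric.

In Section \ref{s:access} we join almost any two points by leaves, orbits and dilations. Hyperbolic quadrilaterals in $M$ change the phase of the transverse motion, and a homoclinic excursion changes its energy. The second device is the scattering map familiar from Arnold diffusion \cite{BT,DLS}.

In Section \ref{s:quantum} we separate variables in a collar of $M$, and convert the quasimodes to eigenfunctions by Hassell's method of varying a parameter \cite{Ha}. For the use of that method with a positive density of quasimodes, compare Gomes \cite{Go}. Baire's theorem combines the two halves in Section \ref{s:proof}.

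\begin{rem}
Ergodic metrics on some product manifolds were constructed by different means by Burns and Gerber \cite{BG}. Part (2) of the theorem comes from an invariant Lagrangian submanifold, much like Kelmer's examples for quantum maps \cite{Ke}.
\end{rem}

\begin{rem}
Our metrics have curvature of both signs, so they have no bearing on the Rudnick--Sarnak conjecture. We obtain \eqref{e:count} only along a subsequence, and we do not settle Problem \ref{p:two} for surfaces.
\end{rem}

\section{Metrics and coordinates}

\subsection{The space of metrics}\label{s:metrics}

Write $G^\theta$ for the geodesic flow on $S^*M$ and $X$ for its generator. If $m\ge3$, let $\Sigma\subset M$ be a closed totally geodesic surface. If $m=2$, let $\Sigma$ be one piece of a geodesic pants decomposition. In both cases $\Sigma$ is a proper closed subset of $M$. It carries a nonelementary Fuchsian subgroup of $\pi_1(M)$, with limit set $\Lambda\subset\R\cup\{\infty\}$, and geodesics with both ends in $\Lambda$ project into $\Sigma$. We normalize so that the geodesic from $\infty$ to $0$ is the axis of an element of this group. Its projection is a closed geodesic $\gamma$, and we fix a unit covector $v_0$ along $\gamma$.

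Geodesics which are asymptotic to $\gamma$ in both directions are dense. Choose one, $c$, which leaves $\Sigma$, and a point of $c\setminus\Sigma$ through which it passes only once. Let $U$ be a closed ball about this point, so small that the concentric ball of three times the radius misses $\Sigma$ and meets $c$ in a single chord.

Let $(x,\eta)\in T^*M$ and $(t,\tau)\in T^*S^1$, where $S^1=\R/2\pi\mathbb Z$. Inner products on $T^*M$ refer to the hyperbolic metric. The constant $\eps>0$ below will be small in terms of $M$, $\gamma$, $c$ and $U$.

\begin{defn}\label{d:G}
The space $\cG$ consists of the metrics with Hamiltonian
\[
H=\tfrac12\Big(A(t)\tau^2+V(t)\big\langle e^{K(x,t)}\eta,\eta\big\rangle\Big),
\]
where
\begin{itemize}
\item $A$ and $V$ are smooth even functions;
\item $K$ is a smooth field of traceless symmetric endomorphisms of $T^*M$, supported in $U\times S^1$ and vanishing to infinite order at $t=0$ and $t=\pi$;
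\item $\|A-1\|_{C^3}+\|V-(1-\eps\cos t)\|_{C^3}+\|K\|_{C^3}<\eps^2$.
\end{itemize}
\end{defn}

This is an open subset of a Fr\'echet space, hence a Baire space. As $V$ is even, $V'(t)=(\eps+O(\eps^2))\sin t$. So the only critical points of $V$ are a minimum at $0$ and a maximum at $\pi$. The corresponding slices are totally geodesic.

\begin{lem}\label{l:pullback}
Every $g\in\cG$ has a quantum limit supported in $\{\eta=0\}$.
\end{lem}

\begin{proof}
Since $\det e^K=1$, the volume form is $A^{-1/2}V^{-m/2}\,dt\,d\vol_M$. Hence $\Delta_g$ preserves the functions of $t$ alone, and acts on them as a periodic Sturm--Liouville operator. The eigenfunctions of that operator are annihilated by all vector fields tangent to $M$, so their quantum limits are supported in $\{\eta=0\}$.
\end{proof}

\subsection{The equations of motion}

From here to the end of Section \ref{s:access} we replace $t$ by arclength on the circle, so that $A=1$. We continue to call the two critical points $0$ and $\pi$. The functions $V-1$ and $K$ are still $O(\eps)$ in $C^3$.

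The set $\Omega=\{\eta\ne0\}\subset T^*N$ has full measure and is invariant under the Hamiltonian flow $\Phi^s$. Write $(x,\eta)=Iv$ with $v\in S^*M$ and $I>0$. By homogeneity, Hamilton's equations have the form
\begin{equation}\label{e:motion}
\dot v=I\,Y(v,t),\qquad \dot I=I^2Y_1(v,t),\qquad \dot t=\tau,\qquad \dot\tau=I^2Y_2(v,t),
\end{equation}
where $Y-X$, $Y_1$ and $Y_2$ are $O(\eps)$ in $C^2$. Outside $U\times S^1$, and also where $t\in\{0,\pi\}$,
\begin{equation}\label{e:free}
Y=V(t)X,\qquad Y_1=0,\qquad Y_2=-\tfrac12V'(t).
\end{equation}
Using the Sasaki metric on $S^*M$, we give $\Omega$ the metric
\begin{equation}\label{e:metric}
|dv|^2+dt^2+10^8\,\frac{dI^2+d\tau^2}{I^2}.
\end{equation}
This is the product of a compact manifold and a rescaled hyperbolic plane. Dilations of $T^*N$ are isometries, and the projection $\Omega\to S^*N$ is uniformly continuous. On any unit ball, the symplectic volume is a constant multiple of the Riemannian volume $\vol$, up to a uniformly bounded factor. Finally, the \emph{clock} of $y\in\Omega$ is
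\[
\sigma_y(s)=\int_0^sI(\Phi^uy)\,du .
\]

\section{Dynamical preliminaries}\label{s:ph}

Put $\kappa=10^{-3}$. In this section and the next, constants are uniform over $\Omega$, and derivatives are taken in exponential charts for \eqref{e:metric}. A \emph{plaque} is a local leaf of a fixed small size.

\begin{prop}\label{p:ph}
If $\eps$ is small, then the following hold for all $g\in\cG$.
\begin{enumerate}
\item $\sigma_y(s)\to\pm\infty$ as $s\to\pm\infty$, locally uniformly in $y$. If $|\sigma_y(s)|\le2$, then $\Phi^s$ has bounded first and second derivatives on a ball of fixed radius about $y$.
\item There is an invariant splitting $T\Omega=E^{\rm s}\oplus E^{\rm c}\oplus E^{\rm u}$, of dimensions $m-1$, $4$, $m-1$. For $s\ge0$ and a unit vector $w$ at $y$ in one of these bundles,
\[
C^{-1}e^{(\nu-\kappa)\sigma_y(s)}\le|D\Phi^sw|\le Ce^{(\nu+\kappa)\sigma_y(s)},
\]
where $\nu=-1,0,1$ respectively. The bundles are uniformly H\"older with exponent $1/10$. As $\eps\to0$, $E^{\rm s}$ and $E^{\rm u}$ converge uniformly to the horospherical bundles of $S^*M$.
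\item $E^{\rm s}$ is tangent to an invariant foliation with complete leaves. A point $z$ is on the leaf of $y$ if and only if $d(\Phi^sz,\Phi^sy)=O(e^{-\sigma_y(s)/2})$ as $s\to\infty$. For $z$ in the plaque of $y$ this distance is at most $Ce^{-(1-\kappa)\sigma_y(s)}d(z,y)$. The same holds for $E^{\rm u}$ with time reversed.
\item For either foliation and any ball of a fixed small radius, there is a measure $\rho$ on the set of plaques such that every measurable subset $Z$ of the ball satisfies
\[
C^{-1}\vol Z\le\int\vol_P(Z\cap P)\,d\rho(P)\le C\vol Z .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) The derivative of $1/I$ along an orbit is $-Y_1$, which is bounded. This gives the first claim. For the second, a dilation reduces us to $I(y)=1$, and then $|s|\le3$. Let $\tau_0=\tau(y)$, and substitute $t=t'+\tau_0s$ and $\tau=\tau'+\tau_0$. For each $s$ this substitution is an isometry. It turns \eqref{e:motion} into a time-dependent system whose right side is bounded in $C^2$ on bounded sets, uniformly in $s$ and $\tau_0$.

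(2) Linearize \eqref{e:motion} in the variables $\delta v$, $\delta t$, $\xi_1=\delta I/I$ and $\xi_2=\delta\tau/I$, and use $\sigma$ as time. The coefficients do not involve $I$ or $\tau$, and they are within $O(\eps)$ of those of
\[
\delta v'=DX\,\delta v+\xi_1X,\qquad \delta t'=\xi_2,\qquad \xi_1'=\xi_2'=0 .
\]
The latter system has rates exactly $\pm1$ on the horospherical bundles. On the remaining four directions its generator has norm $10^{-4}$ for \eqref{e:metric}. The invariant cone criterion gives the splitting, the rates and the convergence.

For H\"older continuity we argue as in \cite[\S6.1]{BS}. Follow two points at a small distance $d$ for $k=\frac15\log(1/d)$ units of the clock of one of them, in either direction. By (1), the two derivatives of the flow differ by $O(de^{(2+3\kappa)k})$. The gaps between the rates then force the splittings to agree up to $O(e^{-(1-2\kappa)k}+de^{(3+4\kappa)k})=O(d^{1/10})$.

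(3) Define $s_k$ by $\sigma_y(s_k)=k$. By (1) and (2), the Hadamard--Perron theorem for sequences of maps \cite[Theorem 6.2.8]{KH} applies to the maps $\Phi^{s_{k+1}-s_k}$ near the points $\Phi^{s_k}y$. It gives plaques of uniform size, characterized by the stated decay. Since $\log I$ is Lipschitz, the clocks of two points on one plaque differ by a bounded amount for $s\ge0$. The characterization is therefore independent of the base point, and the plaques fit together into leaves.

(4) We use the approximation argument of \cite{PS}. Let $h\colon D_1\to D_2$ be the stable holonomy between small smooth transversals which are nearly tangent to $E^{\rm c}\oplus E^{\rm u}$. Put $h_s=\Phi^{-s}h^0\Phi^s$, where $h^0$ is the short holonomy from $\Phi^sD_1$ to $\Phi^sD_2$ along the smooth foliation by stable horospheres in the variable $v$.

The points $\Phi^sz$ and $\Phi^sh(z)$ are $O(e^{-(1-\kappa)\sigma_z(s)})$ apart, and near them $\Phi^{-s}$ expands $\Phi^sD_2$ by $O(e^{2\kappa\sigma_z(s)})$. So on compact subsets $h_s$ is defined for large $s$ and converges uniformly to $h$. Up to time $s$, the orbits of $z$ and $h_s(z)$ approach each other exponentially in $\sigma_z$, and so do the tangent spaces of the transported transversals. By (1), the Jacobians of the $h_s$ are uniformly bounded. Their limit $h$ is a homeomorphism, so it increases volume by at most the same factor. The same is true of $h^{-1}$. Fubini's theorem for a smooth family of transversals now gives (4).
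\end{proof}

\section{Density points of invariant sets}\label{s:density}

Throughout this section $Z\subset\Omega$ is a measurable set which is invariant under the flow and under dilations.

\begin{prop}\label{p:density}
The set of Lebesgue density points of $Z$ is a union of stable leaves and a union of unstable leaves.
\end{prop}

We begin with Hopf's observation. The forward Birkhoff averages of continuous functions on $S^*N$ are constant on stable leaves, and they are dense among the invariant functions in $L^2(S^*N)$. So $Z$ agrees up to a null set with a union of stable leaves. Likewise it agrees up to a null set with a union of unstable leaves.

\subsection{Three families of boxes}

Fix $y\in\Omega$ and times $0=s_0<s_1<\cdots$ such that $\sigma_y(s_k)=k+O(1)$, with increments at most $2$. Put $y_k=\Phi^{s_k}y$ and $L_k=D\Phi^{s_k}(y)$. We identify a neighbourhood of $y_k$ with a ball in $T_{y_k}\Omega$, and write $z_k$ for $\Phi^{s_k}z$ in this chart. For $w=w^{\rm s}+w^{\rm c}+w^{\rm u}\in T_{y_k}\Omega$ let
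\[
|w|_k=\max\big(|w^{\rm s}|,\ |w^{\rm u}|,\ |L_k^{-1}w^{\rm c}|\big).
\]
For an integer $\ell\to\infty$ put $r=e^{-\ell/2}$ and
\begin{gather*}
B_\ell(R)=\{w\in T_y\Omega:|w|_0\le Rr\},\qquad
T_\ell(R)=\{w\in T_{y_\ell}\Omega:|w|_\ell\le Rr\},\\
J_\ell(R)=\{z:|z_k|_k\le Rr\text{ for }0\le k\le\ell\}.
\end{gather*}
We say that $Z$ \emph{fills} one of these families if, for every large $R$, the proportion of the $\ell$-th set lying outside $Z$ tends to zero. Thus $y$ is a density point exactly when $Z$ fills $B$.

\begin{lem}\label{l:boxes}
$Z$ fills $B$ if and only if it fills $T$.
\end{lem}

\begin{proof}
We record two estimates. Suppose that $|z_k|\le r^{3/4}$ for $i\le k\le i'$, where $0\le i\le i'\le\ell$. Each step of the orbit is linear up to an error $O(r^{3/2})$, and $\ell e^{\kappa\ell}r^{3/2}=o(r)$. Hence for $k,k'\in[i,i']$,
\begin{equation}\label{e:linear}
\begin{gathered}
|z_k^{\rm s}|\le C|z_i^{\rm s}|+o(r),\qquad |z_k^{\rm u}|\le C|z_{i'}^{\rm u}|+o(r),\\
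L_k^{-1}z_k^{\rm c}=L_{k'}^{-1}z_{k'}^{\rm c}+o(r).
\end{gathered}
\end{equation}
Next let $w$ be within $r^{3/4}$ of $y_k$, where $k\le\ell$, and let $w'$ be at distance $O(r)$ from $w$ on its stable or unstable plaque. By H\"older continuity the center component of $w'-w$ is $O(r^{1+3/40})=o(re^{-\kappa\ell})$. So
\begin{equation}\label{e:flat}
|w'-w|_k=O(r).
\end{equation}

\emph{Unstable plaques.} Put $\beta_\ell=r^{m-1}/|\det(L_\ell|E^{\rm u})|$. We claim that for each $R$ there are $R'$ and $C_R$ such that, for large $\ell$ and every unstable plaque $P$ which meets $B_\ell(R)$,
\begin{equation}\label{e:plaque}
\vol_P\big(P\cap J_\ell(R)\big)\le C_R\beta_\ell,\qquad
\vol_P\big(P\cap J_\ell(R')\big)\ge C_R^{-1}\beta_\ell .
\end{equation}
Along an orbit which stays within $r^{3/4}$ of that of $y$, the unstable Jacobian of $\Phi^{s_\ell}$ is comparable to its value at $y$, because $\ell r^{3/40}\to0$. The image of $P\cap J_\ell(R)$ under $\Phi^{s_\ell}$ lies in an unstable disc of radius $O(r)$. This proves the first inequality.

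For the second we construct, by induction on $i\le\ell$, a point $z\in P$ with $z_i^{\rm u}=0$ and $|z_k|\le r^{3/4}$ for $k\le i$. For $i=0$ this is possible because $P$ is a graph over $E^{\rm u}(y)$. Given such a point for some $i$, \eqref{e:linear} gives $z_0^{\rm u}=o(r)$, so $z$ is within $O(r)$ of $P\cap B_\ell(R)$. Then \eqref{e:flat} and \eqref{e:linear} give $|z_k|_k=O(r)$ for $k\le i$, with a constant independent of $i$. In particular $|z_{i+1}|=O(re^{\kappa\ell})$. Slide $z_{i+1}$ along its unstable plaque until its unstable component vanishes. This moves $z_0,\dots,z_{i+1}$ by $O(re^{\kappa\ell})=o(r^{3/4})$, which completes the induction.

For $i=\ell$, pull back the unstable disc of radius $r$ about $z_\ell$. By \eqref{e:linear} the result lies in $J_\ell(R')$ for a suitable $R'$. This proves \eqref{e:plaque}.

By \eqref{e:flat}, the inequalities \eqref{e:plaque} also hold with $B$ in place of $J$ and $r^{m-1}$ in place of $\beta_\ell$. Let $Z'$ be a measurable union of unstable leaves. Since $J_\ell(R)\subset B_\ell(R)$, Proposition \ref{p:ph}(4) gives
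\begin{align*}
\beta_\ell^{-1}\vol\big(Z'\cap J_\ell(R)\big)&\le C_R'\,r^{1-m}\vol\big(Z'\cap B_\ell(R')\big),\\
r^{1-m}\vol\big(Z'\cap B_\ell(R)\big)&\le C_R'\,\beta_\ell^{-1}\vol\big(Z'\cap J_\ell(R')\big).
\end{align*}
Apply these to $\Omega$ and to $\Omega\setminus Z$. They show that $Z$ fills $B$ if and only if it fills $J$.

\emph{Stable plaques.} The estimates \eqref{e:linear} and \eqref{e:flat} are symmetric in time. So the same argument applies to the stable plaques which meet $T_\ell(R)$, with the induction running from $i=\ell$ down to $i=0$. It shows that $Z$ fills $T$ if and only if it fills the sets $\Phi^{s_\ell}J_\ell(R)$.

Finally, $\Phi^{s_\ell}$ preserves $Z$ and the symplectic volume, and both $J_\ell(R)$ and its image lie in unit balls. So $Z$ fills $J$ if and only if it fills these images.
\end{proof}

\subsection{Proof of Proposition \ref{p:density}}

Let $y'$ be close to $y$ on its stable plaque. For both points use the times defined by $\sigma_y(s_k)=k$, and mark the objects belonging to $y'$ with a prime. By Lemma \ref{l:boxes} and symmetry, it suffices to show that each $R$ has an $R'$ with $T_\ell(R)\subset T'_\ell(R')$ for large $\ell$.

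Identify the tangent spaces at $y_k$ and $y'_k$ by parallel transport. These points are $O(e^{-(1-\kappa)k})$ apart. Hence the two splittings, and the derivatives of the next step, differ by $O(e^{-k/20})$. Let $\pi'_k$ be the projection on $E^{\rm c}(y'_k)$, and put
\[
Q_k=(L'_k)^{-1}\pi'_kL_k\colon E^{\rm c}(y)\to E^{\rm c}(y').
\]
Then $\|Q_{k+1}-Q_k\|=O(e^{2\kappa k-k/20})$, so the $Q_k$ are bounded. The terms which mix different bundles are $O(e^{\kappa\ell-\ell/20})$. It follows that $|w|'_\ell\le C|w|_\ell$ for all $w$. The two charts differ by $O(e^{-(1-\kappa)\ell})=o(re^{-\kappa\ell})$, and the inclusion follows.

Thus $y$ is a density point if and only if $y'$ is one. Leaves are connected, so this proves the claim for stable leaves. Reversing time proves it for unstable leaves. \qed

\section{Accessibility}\label{s:access}

Let $\sim$ be the equivalence relation on $\Omega$ generated by stable leaves, unstable leaves, orbits and dilations. Up to dilation, a point of $\Omega$ is a pair $(v,w)$, where $w=(t,p)$ lies in the cylinder $\cC=S^1\times\R$ and $p=\tau/I$.

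While the base point of $v$ is outside $U$, \eqref{e:free} shows that $I$ is constant and that the orbit is $(G^\theta v,\psi^\theta w)$, with $\dot\theta=IV(t)$. Here $\psi^\theta$ is the pendulum flow
\[
\frac{dt}{d\theta}=\frac p{V(t)},\qquad \frac{dp}{d\theta}=-\frac{V'(t)}{2V(t)},
\]
which preserves $e(w)=p^2+V(t)$. Its stationary points are $(0,0)$ and $(\pi,0)$, and their complement $\cC^*$ is connected. Proposition \ref{p:ph}(3) gives the following rule.
\begin{equation}\label{e:rule}
\parbox{0.82\textwidth}{If $v$ and $v'$ lie on one stable horosphere and their forward rays miss $U$, then $(v,w)\sim(v',w)$ for all $w$. The same holds for unstable horospheres and backward rays.}
\end{equation}

Let $\Omega_0$ be the null set on which $w$ is stationary. There \eqref{e:free} holds for all $v$, so the leaves through points of $\Omega_0$ are horospheres in the variable $v$. Hence $\Omega_0$ is a union of classes. We will show that, for a generic metric, $\Omega\setminus\Omega_0$ is a single class.

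\begin{lem}\label{l:reach}
Every point of $\Omega\setminus\Omega_0$ is equivalent to $(v_0,w)$ for some $w\in\cC^*$.
\end{lem}

\begin{proof}
Let $W\subset S^*M$ be a piece of the weak stable manifold of $\gamma$ about $v_0$, so small that its forward rays miss $U$. The unstable horospherical foliation of $S^*M$ is minimal. So for any $d>0$ there is $R$ such that every horospherical disc of radius $R$ passes within $d$ of $v_0$. If $\eps$ is small, Proposition \ref{p:ph}(2) shows that the projection to $S^*M$ of every unstable leaf of $\Omega$ passes within $2d$ of $v_0$. It is nearly tangent to the unstable horospheres, so it meets $W$ when $d$ is small. Now apply \eqref{e:rule} and flow along $\gamma$.
\end{proof}

We write $w\sim w'$ for $(v_0,w)\sim(v_0,w')$.

\subsection{Changing the phase}

\begin{lem}\label{l:phase}
We have $w\sim\psi^\theta w$ for all $w\in\cC$ and $\theta\in\R$.
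\end{lem}

\begin{proof}
The numbers $\theta$ for which this holds for all $w$ form a group $\Theta$. Fix $b\in\Lambda\setminus\{0,\infty\}$, and let $d\in\Lambda\setminus\{b,\infty\}$. Starting at $v_0$, move alternately along stable and unstable horocycles through the geodesics with endpoints
\[
(\infty,0),\quad(b,0),\quad(b,d),\quad(\infty,d),\quad(\infty,0).
\]
These geodesics project into $\Sigma$, so \eqref{e:rule} applies to each step. Horocycles at finite points $b,d$ are tangent when the product of their diameters is $(b-d)^2$. So the path multiplies the height of the base point by $(1-d/b)^2$. Flowing back to $v_0$ along $\gamma$, we find that $2\log|1-d/b|\in\Theta$.

The set $\Lambda$ contains the attractor of two M\"obius maps which contract a short interval, away from $b$ and $\infty$, into disjoint subintervals. Let $F\subset\Theta$ be the image of this attractor. It is a Cantor set, and there is $c_0\in(0,1)$ such that each of its cylinders splits into a left and a right cylinder, each having at least $c_0$ times its diameter. We show that a finite sum of copies of $F$ contains an interval; compare \cite{CHM}.

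Suppose that a marker sits at the left end of a cylinder of diameter at least $\delta$. Descend through left subcylinders until the diameter is at most $\delta$, and then pass to the right subcylinder. The marker advances by an amount in $[c_0^2\delta,\delta]$, to the left end of a cylinder of diameter at least $c_0^2\delta$.

Choose $q$ with $(1-c_0^2)^q\le c_0^2$, and let $0<\theta\le\operatorname{diam}F$. Start $q$ markers at $\min F$. Move them in cyclic order, each time taking for $\delta$ the difference between $\theta$ and their total displacement, and stop if $\delta=0$. Each move multiplies $\delta$ by at most $1-c_0^2$, so a marker can always be moved when its turn comes again. The markers converge to points of $F$ with total displacement $\theta$. Hence $\theta\in\Theta$, and $\Theta=\R$.
\end{proof}

\subsection{Changing the energy}

Let $v_-$ and $v_+$ be covectors along $c$, just before and just after it crosses $U$. Take a small disc $D_-$ about $v_-$ in its unstable horosphere. Take also a small hypersurface $D_+\subset S^*M$ through $v_+$, transverse to $X$, and let $D_+^{\rm s}$ be its intersection with the local weak stable manifold of $v_+$. Backward rays from $D_-$ and forward rays from $D_+^{\rm s}$ miss $U$ and are asymptotic to $\gamma$.

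For $w\in\cC$ and $v\in D_-$, follow the orbit of $(v,w)$, with $I=1$ initially, until its $v$-component reaches $D_+$. By \eqref{e:motion} and its linearization, the resulting map $D_-\to D_+$ is $C^1$-close to the one given by $G^\theta$, uniformly in $w$. The latter map meets $D_+^{\rm s}$ transversally at the single point $v_+$. So for small $\eps$ there is exactly one $v$ whose orbit arrives in $D_+^{\rm s}$. We call this orbit segment the \emph{passage} from $w$.

Let $I_+(w)$ and $S(w)\in\cC$ be the final values of $I$ and $w$ on the passage. They depend smoothly on $w$ and on the metric, and $S(\cC^*)\subset\cC^*$. Conservation of $H$, the rule \eqref{e:rule} and Lemma \ref{l:phase} give
\begin{equation}\label{e:scatter}
e(S(w))=e(w)/I_+(w)^2,\qquad S(w)\sim w .
\end{equation}

\begin{prop}\label{p:ergodic}
Suppose that $I_+$ is nonconstant on every $\psi$-orbit in $\cC^*$. Then the geodesic flow of $g$ is ergodic.
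\end{prop}

\begin{proof}
Let $w\in\cC^*$. By \eqref{e:scatter}, $e\circ S$ is nonconstant on the orbit of $w$. Choose a short arc of the orbit on which $e\circ S$ is strictly monotone. We may assume that its image under $S$ lies in an open flow box for $\psi$, in which each level set of $e$ is a single orbit segment. Fix a value $e_*$ strictly between the values at the ends of the arc.

For all $w'$ near $w$, the image of the corresponding arc of the orbit of $w'$ crosses the segment $\{e=e_*\}$. So $w'\sim w$ by Lemma \ref{l:phase} and \eqref{e:scatter}. The classes in $\cC^*$ are therefore open, and there is only one. By Lemma \ref{l:reach}, $\Omega\setminus\Omega_0$ is a single class.

An invariant subset of $S^*N$ determines a set $Z\subset\Omega$ as in Section \ref{s:density}. The density points of $Z$ and those of its complement form two disjoint sets. They are invariant under the flow and dilations, so by Proposition \ref{p:density} they are unions of classes. One of them lies in $\Omega_0$. Hence $Z$ or its complement is null.
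\end{proof}

\begin{prop}\label{p:generic}
The hypothesis of Proposition \ref{p:ergodic} holds on a residual subset of $\cG$.
\end{prop}

\begin{proof}
Let $\mathcal K\subset\cC^*$ be compact. It is an open condition on the metric that $I_+$ be nonconstant on every orbit which meets $\mathcal K$. We show that it is dense, by varying $K$ alone. This does not change $\psi$.

\emph{Step 1.} Let $w\in\cC^*$. Consider a short piece of its passage lying over the interior of $U\times(S^1\setminus\{0,\pi\})$. We claim that some variation of $K$, supported as close as we like to the projection of this piece in $N$, gives $\delta I_+(w)\ne0$.

Keep the initial point of the passage fixed, and let $\zeta_1$ be the first variation of the orbit at the final time. It is tangent to the energy surface. Its symplectic product with a solution $\zeta$ of the linearized flow is $\pm\int d(\delta H)(\zeta)\,ds$. Suppose that $\zeta$ is tangent to the energy surface and is not a multiple of the Hamiltonian field. It then determines a nonzero normal Jacobi field $\mathbf J$.

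The variation $\delta H$ can be any quadratic form in $\eta$ which is traceless for the metric of the slice and has the permitted support. As $m\ge2$, we may take $\delta H=f(x,t)Q(\eta,\eta)$ with $Q(\eta,\eta)>0$ along the piece. Choose $f$ to vanish on the geodesic, with $df(\mathbf J)$ nonnegative and not identically zero. Then $d(\delta H)(\zeta)=df(\mathbf J)\,Q(\eta,\eta)$, and the integral is nonzero. By duality, $\zeta_1$ can be any vector tangent to the energy surface, modulo the flow direction.

Since $S(w)$ is not stationary, we have $(\tau,V'(t))\ne0$ at the end of the passage. So there is a vector tangent to the energy surface with $\delta v=0$ and $\delta I=1$. With this choice of $\zeta_1$, the varied orbit still arrives in $D_+^{\rm s}$ to first order. By the implicit function theorem it is the first variation of the passage. Hence $\delta I_+(w)=1$.

\emph{Step 2.} Let $w_0\in\mathcal K$. Choose $\theta_1,\theta_2$ so that $w_0$, $\psi^{\theta_1}w_0$ and $\psi^{\theta_2}w_0$ are distinct. Their passages project to distinct embedded geodesic arcs in $N$, all running along $c$ in the same direction. These arcs meet each other, and the totally geodesic slices $t=0,\pi$, in finitely many points. So Step 1 lets us vary the three values of $I_+$ independently. Thus
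\[
\Psi(w,K)=\big(I_+(\psi^{\theta_1}w)-I_+(w),\ I_+(\psi^{\theta_2}w)-I_+(w)\big)\in\R^2
\]
has surjective derivative in $K$, on a two-dimensional space of variations, for $w$ in a short closed arc through $w_0$ transverse to $\psi$.

Finitely many such arcs meet all the orbits through $\mathcal K$. Combine their variations into one finite-dimensional family. The arcs have dimension one and the target has dimension two. So by the parametric transversality theorem, for almost every small parameter none of the maps $\Psi$ vanishes on its arc. This proves density. Exhausting $\cC^*$ by compact sets completes the proof.
\end{proof}

\section{From quasimodes in the collar to eigenfunctions}\label{s:quantum}

We return to the original coordinate $t$. In this section $g\in\cG$ is a metric for which
\begin{equation}\label{e:collar}
K=0\quad\text{when }|t|\le3a,
\end{equation}
for some small $a>0$. Such a metric is not ergodic. However, every metric in $\cG$ is a limit of such metrics with $a\to0$, because $K$ vanishes to infinite order at $t=0$.

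Let $b(t)$ be a smooth even function which vanishes for $|t|\le a$, is positive elsewhere, and equals $e^{-1/(|t|-a)}$ for $a<|t|<2a$. For small $s_0>0$ the metrics
\[
g_s=e^{2sb}g,\qquad 0\le s\le s_0,
\]
belong to $\cG$ and satisfy \eqref{e:collar}. They coincide on $\{|t|\le a\}$. Unless we say otherwise, constants may now depend on $g$, $a$ and $s_0$, but not on $s$ or on the large parameter $E$.

\subsection{Separation of variables}

Let $\varrho$ be arclength in the $t$-direction, so that the metric on the collar is $d\varrho^2+V^{-1}g_M$. Let $\{f_k\}$ be an orthonormal eigenbasis of $M$, with eigenvalues $\nu_k$. As in \cite{ES} we use the product ansatz, for which
\begin{equation}\label{e:separate}
-\Delta_g\big(V^{m/4}h(\varrho)f_k\big)=V^{m/4}\big(-h''+qh+\nu_kVh\big)f_k ,
\end{equation}
where $q=V^{m/4}(V^{-m/4})''$.

\begin{lem}\label{l:quasi}
There is $c_1>0$ with the following property. For large $E$ there is a finite union $\cW\subset[E/2,3E]$ of open intervals, of total length $O(E^{-n/2})$, which contains at least $c_1E^{n/2}$ eigenvalues of each $g_s$.
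\end{lem}

\begin{proof}
By Weyl's law there are $\asymp E^{m/2}$ indices $k$ with $E\le\nu_k\le2E$. For each of them consider the operator $-\partial_\varrho^2+q+\nu_kV$ on $\{|t|\le a\}$, with Dirichlet conditions. By the min--max principle, with test functions supported in $\{|t|<a/8\}$, it has $\asymp\sqrt E$ eigenvalues below $\nu_kV(a/4)$. For these eigenvalues, the potential exceeds the eigenvalue by a positive multiple of $E$ on $\{|t|\ge a/3\}$. By Agmon's estimate, the normalized eigenfunctions are $O(e^{-c'\sqrt E})$ in $H^1(\{|t|\ge a/2\})$, for some $c'>0$.

Cut them off in $\{a/2<|t|<a\}$ and insert them in \eqref{e:separate}. We obtain $\asymp E^{n/2}$ functions which are orthonormal, and are eigenfunctions of every $g_s$, up to exponentially small errors. Let $\cW$ be the union of the intervals of radius $E^{-n}$ about their approximate eigenvalues. The spectral projector of $g_s$ for $\cW$ changes each of these functions by an exponentially small amount. It is therefore injective on their span.
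\end{proof}

\subsection{Varying the metric outside the collar}

\begin{lem}\label{l:select}
For large $E$ there is $s=s(E)\in[0,s_0]$ such that every normalized eigenfunction $\phi$ of $g_s$ with eigenvalue in $\cW$ satisfies $\int b|\phi|^2=O(E^{-1})$.
\end{lem}

\begin{proof}
By analytic perturbation theory, the ordered eigenvalues $\lambda_i(s)$ are continuous and piecewise analytic. Differentiate the Rayleigh quotient. For almost every $s$ and a suitable real eigenbasis we get
\[
\lambda_i'=(n-2)\int b|\nabla\phi_i|^2-n\lambda_i\int b\phi_i^2
=-2\lambda_i\int b\phi_i^2+\frac{n-2}2\int(\Delta b)\phi_i^2 ,
\]
where all quantities refer to $g_s$. Our choice of $b$ gives $|\Delta b|\le Cb(1+|\log b|)^4$. Treating the regions $b\ge E^{-n-1}$ and $b<E^{-n-1}$ separately, we deduce that
\[
-\lambda_i'\ge\lambda_i\int b\phi_i^2-E^{-n}\qquad\text{whenever }\lambda_i(s)\in\cW .
\]
On the other hand, a change of variables gives
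\[
-\int_0^{s_0}\mathbf 1_\cW(\lambda_i)\,\lambda_i'\,ds\le|\cW| .
\]
Only $O(E^{n/2})$ of the curves $\lambda_i$ meet $\cW$. Summing over them,
\[
\frac E2\int_0^{s_0}\sum_{\lambda_i(s)\in\cW}\Big(\int b\phi_i^2\Big)ds\le CE^{n/2}\big(|\cW|+E^{-n}\big)\le C' .
\]
So the inner sum is $O(E^{-1})$ for some $s$. That sum is the trace of the nonnegative form $\int b|\phi|^2$ on the spectral subspace, and the lemma follows.
\end{proof}

\subsection{Identifying the limit}

To compare different metrics, we view $S^*N$ as the bundle of rays in $T^*N$. We transport functions to $L^2(dt\,d\vol_M)$ by multiplying by the square root of the volume density, and we use one quantization on that space. The measure $L_M$ is then independent of the metric.

\begin{prop}\label{p:limit}
Let $\alpha\in C^\infty(S^*N)$ have $L_M(\alpha)=0$, and let $d$ be the number of eigenvalues of $g_{s(E)}$ in $\cW$. Then, uniformly over eigenbases of $g_{s(E)}$,
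\[
\frac1d\sum_{\lambda_i\in\cW}|\mu_i(\alpha)|^2\le C_\alpha a^2+o(1)\qquad(E\to\infty),
\]
where $C_\alpha$ depends only on $\alpha$.
\end{prop}

\begin{proof}
Write $H_s$ and $V_s$ for the data of $g_s$. By \eqref{e:collar}, the function $e=2H_s/I^2$ is conserved while $|t|\le3a$. Let $\chi$ be a smooth function of $e$, with values in $[0,1]$, which equals $1$ for $e\le V(a)$ and vanishes for $e\ge\min_sV_s(2a)$. Extend it by zero to $S^*N$. It is smooth and invariant under the flow, and it equals $1$ on every orbit which stays in $\{|t|\le a\}$. On its support $t$ and $\tau/I$ are $O(a)$, with absolute constants. Let $\alpha_0(v)$ be the restriction of $\alpha$ to $S^*M$, and write
\[
\alpha=\chi(\alpha-\alpha_0)+(1-\chi)\alpha+\chi\alpha_0 .
\]

The first term is bounded by $C_\alpha a$. So its matrix elements are at most $C_\alpha a+o(1)$.

The matrix elements of the second term tend to zero, uniformly for $\lambda_i\in\cW$. Otherwise we could pass to a subsequence along which $s(E)\to s_*$ and the offending lifts converge. The limit is invariant under the flow of $g_{s_*}$, and by Lemma \ref{l:select} it is supported in $\{|t|\le a\}$. So $\chi=1$ on its support, a contradiction.

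For the third term we use the variance inequality from the proof of quantum ergodicity \cite[Chapter 15]{Zw}. It follows from Egorov's theorem and the local Weyl law, both of which are uniform on our compact family of metrics. With $\langle\cdot\rangle_T$ denoting the average along the flow up to time $T$, it reads
\[
\sum_{\lambda_i\le3E}|\mu_i(\chi\alpha_0)|^2\le CE^{n/2}\big\|\langle\chi\alpha_0\rangle_T\big\|_{L^2}^2+o_T(E^{n/2}).
\]
On the support of $\chi$ the variable $v$ at time $u$ is $G^{\theta(u)}v$, where $\theta$ does not depend on $v$ and $\theta'\ge1/2$. The flow $G^\theta$ is mixing and $\alpha_0$ has mean zero. So
\[
\frac1{T^2}\int_0^T\!\!\int_0^T\big\langle\alpha_0\circ G^{\theta(u)-\theta(u')},\alpha_0\big\rangle_{L^2(S^*M)}\,du\,du'\longrightarrow0,
\]
uniformly in $s$ and in the transverse variables. Hence the sum is $o(E^{n/2})$. By Lemma \ref{l:quasi} this is $o(d)$.
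\end{proof}

\section{Generic scarring and the proof of Theorem \ref{t:main}}\label{s:proof}

Part (1) follows from Propositions \ref{p:ergodic} and \ref{p:generic}, and part (2) is Lemma \ref{l:pullback}. It remains to prove (3).

Let $\alpha_1,\alpha_2,\dots$ be smooth functions which are dense in the space of $\alpha\in C(S^*N)$ with $L_M(\alpha)=0$. Let $\cU_k\subset\cG$ be the set of metrics for which there is a finite union $\cW$ of bounded open intervals, with no endpoint in the spectrum, having the following two properties.
\begin{enumerate}
\item[(a)] If $d$ is the number of eigenvalues in $\cW$ and $j$ is the largest of their indices, then $j\ge k$ and $d>2\omega(j)j$.
\item[(b)] For every orthonormal eigenbasis,
\[
\sum_{\lambda_i\in\cW}\ \sum_{l\le k}|\mu_i(\alpha_l)|^2<\frac d{2k^2}.
\]
\end{enumerate}

The set $\cU_k$ is open. Indeed, for a fixed $\cW$ the numbers $d$ and $j$ are locally constant. Moreover, along a convergent sequence of metrics, any eigenbases of the spectral subspaces for $\cW$ have a subsequence converging to an eigenbasis for the limit metric. So failure of (b) passes to the limit.

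The set $\cU_k$ is also dense. Approximate a given metric by one satisfying \eqref{e:collar}, with $a$ so small that $\sum_{l\le k}C_{\alpha_l}a^2<1/(4k^2)$. Choose $s_0$ as small as desired, and then take $E$ large. For the metric $g_{s(E)}$, Proposition \ref{p:limit} gives (b). By Lemma \ref{l:quasi} we have $c_1E^{n/2}\le d\le j\le CE^{n/2}$, and this gives (a) because $\omega(j)\to0$. Shrinking the intervals slightly, without losing any eigenvalue, moves their endpoints off the spectrum.

Now let $g\in\bigcap_k\cU_k$ and fix an eigenbasis. For each $k$ take the corresponding $\cW_k$, $d_k$ and $j_k$. Let $\cJ_k$ be the set of $i$ such that $\lambda_i\in\cW_k$ and $|\mu_i(\alpha_l)|\le1/k$ for all $l\le k$. By (b) and (a),
\[
\cJ_k\subset[1,j_k],\qquad\#\cJ_k\ge d_k/2>\omega(j_k)j_k .
\]
A given index lies in only finitely many $\cJ_k$. To see this, include among the $\alpha_l$ a nonzero function $\alpha\ge0$ on $N$ which vanishes exactly on $M$; then $\mu_i(\alpha)>0$ for each $i$. So $\cJ=\bigcup_k\cJ_k$ is infinite, and it satisfies \eqref{e:count}.

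Each $\cJ_k$ is finite, so $\mu_i(\alpha_l)\to0$ along $\cJ$ for every $l$. Every quantum limit along $\cJ$ is therefore a probability measure which annihilates all the $\alpha_l$, and the only such measure is $L_M$. This proves (3).

Since $\cG$ is a Baire space, the residual sets in (1) and (3) have dense intersection. Any metric in it has the properties stated at the beginning of the paper. \qed

\begin{rem}
The choices are made in the following order.
\begin{itemize}
\item Fix $M$, and then $\gamma$, $c$ and $U$ as in Section \ref{s:metrics}.
\item Fix $\eps$ small enough for Proposition \ref{p:ph}, Lemma \ref{l:reach} and the construction of passages. This determines $\cG$, independently of $\omega$.
\item To approximate a given metric by one in $\cU_k$, choose first $a$, then $s_0$, then $E$, and finally $s(E)$.
\end{itemize}
\end{rem}

\begin{thebibliography}{99}

\bibitem{BSS} A. B\"acker, R. Schubert and P. Stifter, \emph{On the number of bouncing ball modes in billiards}, J. Phys. A \textbf{30} (1997).

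\bibitem{BT} S. Bolotin and D. Treschev, \emph{Unbounded growth of energy in nonautonomous Hamiltonian systems}, Nonlinearity \textbf{12} (1999).

\bibitem{BS} M. Brin and G. Stuck, \emph{Introduction to dynamical systems}, Cambridge University Press, 2002.

\bibitem{Br} S. Brooks, \emph{Logarithmic-scale quasimodes that do not equidistribute}, Int. Math. Res. Not. (2015).

\bibitem{BG} K. Burns and M. Gerber, \emph{Ergodic geodesic flows on product manifolds with low dimensional factors}, J. Reine Angew. Math. \textbf{450} (1994).

\bibitem{BW} K. Burns and A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. \textbf{171} (2010).

\bibitem{CHM} C. Cabrelli, K. Hare and U. Molter, \emph{Sums of Cantor sets}, Ergodic Theory Dynam. Systems \textbf{17} (1997).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Ergodicit\'e et fonctions propres du laplacien}, Comm. Math. Phys. \textbf{102} (1985).

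\bibitem{CP} Y. Colin de Verdi\`ere and B. Parisse, \emph{\'Equilibre instable en r\'egime semi-classique I: concentration microlocale}, Comm. Partial Differential Equations \textbf{19} (1994).

\bibitem{DLS} A. Delshams, R. de la Llave and T. M. Seara, \emph{A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\mathbb T^2$}, Comm. Math. Phys. \textbf{209} (2000).

\bibitem{Do} H. Donnelly, \emph{Quantum unique ergodicity}, Proc. Amer. Math. Soc. \textbf{131} (2003).

\bibitem{EN} S. Eswarathasan and S. Nonnenmacher, \emph{Strong scarring of logarithmic quasimodes}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem{ES} S. Eswarathasan and L. Silberman, \emph{Scarring of quasimodes on hyperbolic manifolds}, arXiv:1609.04912.

\bibitem{Go} S. Gomes, \emph{Percival's conjecture for the Bunimovich mushroom billiard}, Nonlinearity \textbf{31} (2018).

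\bibitem{GPS} M. Grayson, C. Pugh and M. Shub, \emph{Stably ergodic diffeomorphisms}, Ann. of Math. \textbf{140} (1994).

\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by A. Hassell and L. Hillairet, Ann. of Math. \textbf{171} (2010).

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{Ke} D. Kelmer, \emph{Scarring on invariant manifolds for perturbed quantized hyperbolic toral automorphisms}, Comm. Math. Phys. \textbf{276} (2007).

\bibitem{LZ} Z. Li and M. Zworski, \emph{Bouncing-ball modes in ergodic billiards}, arXiv:2609.36501.

\bibitem{LBK} S. L\"ock, A. B\"acker and R. Ketzmerick, \emph{Coupling of bouncing-ball modes to the chaotic sea and their counting function}, Phys. Rev. E \textbf{85} (2012).

\bibitem{MR} J. Marklof and Z. Rudnick, \emph{Quantum unique ergodicity for parabolic maps}, Geom. Funct. Anal. \textbf{10} (2000).

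\bibitem{PS} C. Pugh and M. Shub, \emph{Ergodicity of Anosov actions}, Invent. Math. \textbf{15} (1972).

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).

\bibitem{Sh} A. I. Shnirelman, \emph{Ergodic properties of eigenfunctions}, Uspekhi Mat. Nauk \textbf{29} (1974).

\bibitem{Z87} S. Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. \textbf{55} (1987).

\bibitem{Z94} S. Zelditch, \emph{On the rate of quantum ergodicity I: upper bounds}, Comm. Math. Phys. \textbf{160} (1994).

\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
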